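# K-semistability of Fano varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

Let $X$ be a normal projective variety of dimension $n\ge1$ over an algebraically closed field $k$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $-(K_X+\Delta)$ is $\mathbb Q$-Cartier and ample. I call $(X,\Delta)$ a *Fano pair*, and impose no further condition on its singularities. The pair is K-semistable if no test configuration has negative Donaldson–Futaki invariant. One may also test it against a prime divisor $E$ over $X$, by comparing the log discrepancy $A(E)$ with the expected order of vanishing
$$S(E)=\frac1{(-K_X-\Delta)^n}\int_0^\infty \operatorname{vol}(-K_X-\Delta-tE)\,dt .$$

In characteristic zero, three theorems make the definition usable. Fujita [8] and Li [14] proved that K-semistability is equivalent to the inequalities $A(E)\ge S(E)$. Zhuang [21] proved that it can be checked on test configurations which are equivariant under a given group and defined over a given ground field. He also proved that it is preserved by products [20]. These proofs depend on resolution of singularities, vanishing theorems and the minimal model program.

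Xu and Zhuang [19, §2] ask whether the moduli theory built on such results extends to positive characteristic. They name the lack of resolutions and minimal models as the main obstacle. Hattori and Odaka [9] have studied a Frobenius analogue of the threshold $\inf A/S$. As far as I know, none of the three theorems has been available in characteristic $p$ in arbitrary dimension. I will prove all three for K-semistability, in every dimension and every characteristic $p>0$ (Theorems 8, 9 and 11). In the second, the group is smooth and the ground field is perfect.

The main point is that a bound on the log discrepancy can be written as a family of multilinear inequalities, by taking determinants over the subfields of $q$-th powers. Such inequalities define a convex set of filtrations. As in Kempf's theory of instability [12], convexity gives a unique optimal filtration, and uniqueness makes it invariant and rational.

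I do not treat K-polystability, and I do not prove that $\inf A/S$ is attained.

## §1.

Throughout, $k$ has characteristic $p>0$ and $q$ denotes a power of $p$. Valuations are trivial on $k$, and real unless stated otherwise. A *divisorial* valuation is one of the form $c\cdot\operatorname{ord}_E$ with $c\in\mathbb Q_{\ge0}$, so the trivial valuation is included. By Abhyankar's inequality, restrictions of divisorial valuations to subfields are divisorial. So are their extensions to finite field extensions. The divisorial valuations of a function field are dense among all its valuations for pointwise convergence [6, Theorem 2.14].

Let $K$ be a function field of transcendence degree $d$ over $k$, with a non-zero $r$-canonical form $\Omega$. For $x=(x_1,\dots,x_d)\in K^d$ put
$$J(x)=(dx_1\wedge\dots\wedge dx_d)^{\otimes r}/\Omega\in K .$$
Call $x$ a *coordinate system* if $J(x)\ne0$. Then $K/k(x)$ is finite and separable, and the monomials $x^\alpha$ with $0\le\alpha_i<q$ form a basis of $K$ over $K^q$. For a valuation $v$, set
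$$\lambda(v,x)=\sum_i v(x_i)-\frac1r\,v(J(x)),\qquad a(v)=\sup_x\lambda(v,x),$$
where $x$ runs over the coordinate systems. This is a version of the Kähler seminorm of $\Omega$ studied by Temkin [16].

Write $\theta_i=x_i\,\partial/\partial x_i$. If $y$ is another coordinate system, then
$$\lambda(v,y)=\lambda(v,x)-v\big(\det(\theta_iy_j/y_j)\big).$$
Consequently,
$$v(\theta_if)\ge v(f)-\eta\ \text{ for all } i,f\quad\Longrightarrow\quad a(v)\le\lambda(v,x)+d\eta. \tag{1}$$

Suppose that $v=c\cdot\operatorname{ord}_E$. Call $x$ *adapted* to $v$ if $x_1$ is a uniformizer at $E$ and $x_2,\dots,x_d$ reduce to a separating transcendence basis of $k(E)$. For such $x$, (1) gives
$$a(v)=\lambda(v,x)=c\,(1+\operatorname{ord}_E(\Omega)/r).$$
Thus $a$ extends the log discrepancy to all valuations.

The first lemma replaces the use of a log resolution. Its proof expands functions on a disc about the generic point, in the manner of Dwork.

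**Lemma 1.** *Assume that $a(v)<\infty$. Given $f_1,\dots,f_l\in K^\times$ and $\varepsilon>0$, there is a divisorial valuation $w$ with $a(w)\le a(v)+\varepsilon$ and $|w(f_j)-v(f_j)|<\varepsilon$ for all $j$.*

*Proof.* Let $\varepsilon_0>0$ be small, and choose $x$ with $\lambda(v,x)>a(v)-\varepsilon_0$. Add the $x_i$ and $J(x)$ to the list of the $f_j$. If $\theta_if\neq0$, replacing $x_i$ by $f$ gives another coordinate system. Hence $v(\theta_if)\ge v(f)-\varepsilon_0$ for all $f\in K$.

Write $f=\sum c_\alpha^qx^\alpha$ with $0\le\alpha_i<q$. When $q=p$, the projection onto the term of index $\alpha$ is $\prod_i(1-(\theta_i-\alpha_i)^{p-1})$. It lowers $v$ by at most $d(p-1)\varepsilon_0$. Applying this repeatedly to the coefficients gives, for every $q$,
$$v(c_\alpha^qx^\alpha)\ge v(f)-d(q-1)\varepsilon_0 .$$

Let $\tau:K\to K[[z_1,\dots,z_d]]$ be the Taylor homomorphism. It is determined by the conditions $\tau(f)\equiv f \bmod (z)$ and $\tau(x_i)=\tilde x_i:=x_i(1+z_i)$. If $|\beta|<q$, the coefficient of $z^\beta$ in $\tau(f)$ is $\sum_\alpha\binom\alpha\beta c_\alpha^qx^\alpha$. For $\beta\ne0$ we may take $q\le p|\beta|$. So this coefficient has value at least $v(f)-dp\,\varepsilon_0|\beta|$.

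Fix a rational $\eta$ with $dp\,\varepsilon_0<\eta<2dp\,\varepsilon_0$. For a valuation $u$, let $\mathcal T_u$ be the ring of series $\sum b_\beta z^\beta$ over the completion of $(K,u)$ such that $u(b_\beta)+\eta|\beta|\to\infty$. It is complete for the Gauss valuation
$$u_\eta=\min_\beta\,(u(b_\beta)+\eta|\beta|).$$
Call a non-zero series *dominated* if this minimum is attained only at $\beta=0$. A dominated series is a unit. We have shown that $\tau(f)$ is a dominated element of $\mathcal T_v$ for every $f\ne0$.

Next we show that enough of this survives a small change of $v$. Write $K=k(x,y)$, where $P(x,y)=0$ for a polynomial $P$ with $P_y(x,y)\ne0$. Express each $f_j$ as a quotient of polynomials in $x,y$, and let $Q$ run over the numerators and denominators. Let $y_N$ be the truncation of $\tau(y)$ in degree $N$. Expand
$$P(\tilde x,y_N+Y)=\sum P_iY^i,\qquad Q(\tilde x,y_N+Y)=\sum Q_iY^i ,$$
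with $P_i,Q_i\in K[z]$. As $N\to\infty$, these coefficients converge in $\mathcal T_v$, and $P_0\to0$. We can therefore choose $\rho$, and then $N$, so that for $u=v$ the series $P_1$ and $Q_0$ are dominated and
$$u_\eta(P_0/P_1)>\rho,\qquad u_\eta(P_i/P_1)+(i-1)\rho>0\ \ (i\ge2),\qquad u_\eta(Q_i/Q_0)+i\rho>0\ \ (i\ge1).$$
These are open conditions on the values of finitely many elements of $K$. So they hold for a divisorial $u$, which we may take as close to $v$ on the $f_j$ as we please.

The series $P_0$ has no constant term. The map
$$Y\mapsto-\Big(P_0+\sum_{i\ge2}P_iY^i\Big)\Big/P_1$$
is therefore a contraction of the set of $Y\in\mathcal T_u$ with no constant term and $u_\eta(Y)\ge\rho$. Its fixed point gives a root $y_N+Y$ of $P(\tilde x,\cdot)$ with constant term $y$. There is only one formal root with this constant term, namely $\tau(y)$. Thus $\tau$ maps $k[x,y]$ into $\mathcal T_u$, and each $\tau(Q)$ is dominated.

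Let $w$ be the valuation of $K$ which equals $u_\eta\circ\tau$ on $k[x,y]$. Then $w(f_j)=u(f_j)$. On $k(x)$, it is the restriction of the divisorial valuation $u_\eta$ of $K(z)$ along the embedding $x\mapsto\tilde x$. Hence $w$ is divisorial.

Finally, $\tau(\theta_if)=(1+z_i)\,\partial\tau(f)/\partial z_i$. This gives $w(\theta_if)\ge w(f)-\eta$ on $k[x,y]$, and then on $K$ by the quotient rule. By (1), $a(w)\le\lambda(u,x)+d\eta$. The right side is at most $a(v)+\varepsilon$ when $\varepsilon_0$ is small and $u$ is close to $v$. Q.E.D.

## §2.

Put $\kappa=q^d(q-1)/2$. For a list $\mathbf f$ of $q^d$ elements of $K$, let $\det_x(\mathbf f)\in K^q$ be its determinant in the basis $(x^\alpha)$. Given $r$ such lists, define
$$W_q(\mathbf f_1,\dots,\mathbf f_r)=J(x)^{\kappa}\prod_{l=1}^r{\det}_x(\mathbf f_l).$$
This is a $k$-multilinear function of $rq^d$ arguments $f_j$. I will write it as $W_q(f)$.

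**Lemma 2.** (a) *$W_q$ does not depend on $x$.*

(b) *If $v$ is divisorial, then $v(W_q(f))\ge\sum_j v(f_j)-r\kappa\,a(v)$.*

*Proof.* For (a), we must show that $\det_x(y^\alpha)=\det(\partial y_i/\partial x_j)^\kappa$ for any coordinate system $y$. Extend scalars to
$$K\otimes_{K^q}K=K[\delta x]/(\delta x_1^q,\dots,\delta x_d^q),\qquad \delta f=1\otimes f-f\otimes1 .$$
The bases $(1\otimes x^\alpha)$ and $((\delta x)^\alpha)$ differ by a unitriangular matrix, and likewise for $y$. Now filter by the powers of the maximal ideal. On the associated graded algebra, the passage from $(\delta x)^\alpha$ to $(\delta y)^\alpha$ is the action of the Jacobian matrix in a representation of $GL_d$. The determinant of this representation is a power of $\det$, and scalar matrices show that the exponent is $\kappa$.

For (b), take $x$ adapted to $v$. Then $v(\sum c_\alpha^qx^\alpha)=\min v(c_\alpha^qx^\alpha)$. Hence
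$$v({\det}_x\mathbf f)\ge\sum_{f\in\mathbf f} v(f)-\sum_\alpha v(x^\alpha)=\sum_{f\in\mathbf f} v(f)-\kappa\sum_iv(x_i).$$
As $a(v)=\lambda(v,x)$, the result follows. Q.E.D.

We return to the Fano pair. Choose $r$ so that $r\Delta$ is integral and $L=-r(K_X+\Delta)$ is a very ample Cartier divisor. Put
$$R_m=H^0(X,mL),\qquad R=\bigoplus R_m,\qquad K=\operatorname{Frac}R,\qquad d=n+1.$$
A non-zero rational section $s$ of $L$ is an element of $K$ of degree one. Its dual is an $r$-canonical form $\omega_s$ on $X$. The form
$$\Omega=s\cdot\omega_s\cdot(ds/s)^{r}$$
does not depend on $s$. It is homogeneous, and it is invariant under automorphisms of the pair. Its divisor on $\operatorname{Spec}R$ is $-r$ times the cone over $\Delta$. Using adapted coordinates at the primes of height one, we see that $J$ and $W_q$ take values in $R$ when their arguments lie in $R$.

A divisorial valuation $u$ of $k(X)$ is evaluated on sections by trivializing at its centre. For $c\in\mathbb Q$ and $f_m\in R_m$, put
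$$u_c\Big(\sum f_m\Big)=\min_m\,(u(f_m)+rmc).$$
The $u_c$ are exactly the $\mathbb G_m$-invariant divisorial valuations of $K$. Apply (1) to the coordinates $(x,s)$, where $x$ is adapted to $u$ and $s$ generates $L$ at its centre. This gives
$$a(u_c)=A(u)+c. \tag{2}$$

A *filtration* of a finite-dimensional vector space is a function $\chi$ which, in some basis $(s_j)$, has the form
$$\chi\Big(\sum b_js_j\Big)=\min\{\chi(s_j):b_j\ne0\}.$$
The real numbers $\chi(s_j)$ are its weights. Any two filtrations are diagonal in a common basis. Averaging their weights in this basis defines their *midpoint*.

By a filtration of $R$, I mean a filtration of each $R_m$, with weights in $[0,Cm]$ for some constant $C$, such that $\chi(fg)\ge\chi(f)+\chi(g)$. On an inhomogeneous element we take the minimum over its components. Let $S_m(\chi)$ be the mean weight on $R_m$, divided by $rm$.

The limit $S(\chi)=\lim S_m(\chi)$ exists. For $\chi=\operatorname{ord}_E$ it is $S(E)$. Moreover, for every $\varepsilon>0$ there is an $m_0$, independent of $\chi$, such that
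$$S_m(\chi)\le(1+\varepsilon)S(\chi)\quad\text{for } m\ge m_0 . \tag{3}$$
See [1, §2 and Corollary 2.10]. The proofs use only the Okounkov body at a smooth point, and hold in any characteristic.

Say that a filtration $\chi$ of $R$ has *discrepancy at most $a$* if
$$\chi(W_q(f))\ge\sum_j\chi(f_j)-r\kappa a$$
for all $q$ and all $f_j\in R$. By Lemma 2 and (2), a divisorial valuation $u$ of $k(X)$ has discrepancy at most $A(u)$.

In characteristic zero, convexity of log discrepancies along segments of filtrations is proved with multiplier ideals [18]. With the present definition it is formal.

**Lemma 3.** *The midpoint of two filtrations of $R$ of discrepancy at most $a$ is a filtration of $R$ of discrepancy at most $a$.*

*Proof.* The midpoint $\chi$ of $\chi_0$ and $\chi_1$ satisfies $\chi\ge(\chi_0+\chi_1)/2$, with equality on a common homogeneous basis. Hence the inequalities for products and for $W_q$ hold when the arguments are basis vectors. They follow in general by multilinearity. Q.E.D.

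We must now get back from filtrations to valuations. The two operations on seminorms used below are those of [2, §1.3.2].

**Lemma 4.** *If $\chi$ has discrepancy at most $a$, there is a valuation $v$ of $K$ with $v\ge\chi$ on $R$ and $a(v)\le a$.*

*Proof.* Put $\chi^\infty(f)=\lim\chi(f^N)/N$. This is finite for $f\ne0$. Let $x\in R^d$ be a coordinate system, and evaluate $W_q$ on $r$ copies of $(x^\alpha)$. We get
$$\chi(J(x)^\kappa)\ge r\sum_\alpha\sum_i\chi(x_i^{\alpha_i})-r\kappa a .$$
Uniformly in $\alpha$, we have $\chi(x_i^{\alpha_i})=\alpha_i\chi^\infty(x_i)+o(q)$. Divide by $\kappa$ and let $q\to\infty$. Then $\psi=\chi^\infty$ satisfies
$$\psi(J(x))\ge r\sum_i\psi(x_i)-ra\qquad\text{for all }x\in R^d. \tag{4}$$

Choose a non-zero $g\in R$ such that $R[1/g]$ is smooth and $\Omega$ has no zeros or poles on it. Let $\mathcal S$ be the set of functions $\psi:R\to[0,\infty]$ such that

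- $e^{-\psi}$ is a power-multiplicative non-archimedean ring seminorm, trivial on $k$;
- $\psi\ge\chi$ and $\psi(g)=\chi^\infty(g)$;
- (4) holds.

This set contains $\chi^\infty$ and the supremum of any of its non-empty chains. Let $\psi$ be a maximal element.

For $h$ with $\psi(h)<\infty$, define the increasing limit
$$\psi_h(f)=\lim_N\big(\psi(fh^N)-N\psi(h)\big).$$
This again gives a power-multiplicative seminorm. We have $\psi_h\ge\psi$ and $\psi_h(fh)=\psi_h(f)+\psi(h)$. It also satisfies (4), because $J(h^Nx)=h^{rdN}J(x)$ when $p$ divides $N$.

In particular $\psi_g\in\mathcal S$, so $\psi_g=\psi$. Thus $\psi(fg)=\psi(f)+\psi(g)$ for all $f$. It follows that $\psi_h(g)=\psi(g)$ for every $h$ as above. So $\psi_h\in\mathcal S$, and $\psi_h=\psi$. Therefore $\psi(fh)=\psi(f)+\psi(h)$ for all $f$ and $h$.

The prime ideal $\mathfrak p=\{\psi=\infty\}$ does not contain $g$. Suppose that $\mathfrak p\ne0$. As $k$ is perfect, $R/\mathfrak p$ is generically smooth. So there is an $x\in R^d$ with $x_1\in\mathfrak p$ and $J(x)\notin\mathfrak p$, contradicting (4).

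Hence $\psi$ extends to a valuation $v$ of $K$. Multiplying the $x_i$ by a non-zero $p$-th power does not change $\lambda(v,x)$. So (4) gives $a(v)\le a$. Q.E.D.

**Lemma 5.** *Let $H$ be a smooth connected algebraic group acting on $(X,\Delta)$. Let $\chi$ have discrepancy at most $a$. Fix $m\ge1$ and $\varepsilon>0$. Let $\chi^*$ be an $H$-invariant filtration of $R_m$ with $0\le\chi^*\le\chi+\varepsilon$. Then there are an $H$-invariant divisorial valuation $u$ of $k(X)$ and a number $c\ge0$ such that*
$$A(u)+c\le a+3\varepsilon,\qquad u+rmc\ge\chi^*-2\varepsilon\ \text{ on }R_m .$$

*Proof.* Take $v$ from Lemma 4, and apply Lemma 1 to a basis which diagonalizes $\chi^*$. We get a divisorial valuation $w$ of $K$ with $a(w)\le a+\varepsilon$ and $w\ge\chi^*-2\varepsilon$ on $R_m$.

The group $H'=H\times\mathbb G_m$ acts on $\operatorname{Spec}R$. If $w$ is a multiple of $\operatorname{ord}_E$, take the same multiple of $\operatorname{ord}_{H'\times E}$ and restrict it to $K$ along the action map. The result is an $H'$-invariant divisorial valuation $w'$. For each $f\in K$ it satisfies $w'(f)=w(hf)$ for general $h\in H'(k)$.

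As $\chi^*$ is invariant, $w'\ge\chi^*-2\varepsilon$ on $R_m$. As $H'$ multiplies $\Omega$ by scalars, $\lambda(w',x)=\lambda(w,hx)$ for general $h$. Thus $a(w')\le a(w)$.

Write $w'=u_c$. By (2), $A(u)+c\le a+\varepsilon$. Evaluating on a section which does not vanish at the centre of $u$ gives $c\ge-2\varepsilon$. Replace $c$ by $\max(c,0)$. Q.E.D.

## §3.

We next recall the description of test configurations in [5]. The facts listed here come from intersection theory and Riemann–Roch on normal varieties. They do not depend on the characteristic.

Let $\chi$ be a filtration of one space $R_m$, with integral weights and diagonal basis $(s_j)$. Embed $X\times\mathbb G_m$ in $\mathbb P^N\times\mathbb A^1$ by $([t^{-\chi(s_j)}s_j],t)$. Normalize the closure, and compactify it trivially at $t=\infty$. We get $\mathcal Y\to\mathbb P^1$ with a relatively ample line bundle $\mathcal M$. Every normal ample test configuration arises in this way, up to a multiple of the polarization. It is recorded by the function
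$$\varphi(u)=\frac1{rm}\max_{0\ne s\in R_m}\big(\chi(s)-u(s)\big)$$
on divisorial valuations.

Let $E$ be a component of $\mathcal Y_0$, of multiplicity $b_E$. Then $b_E^{-1}\operatorname{ord}_E$ is the Gauss extension, with $t$ of value $1$, of a divisorial valuation $u_E$ of $k(X)$. The log discrepancy of $E$ for the pair $(X\times\mathbb A^1,\Delta\times\mathbb A^1+X\times0)$ is $b_EA(u_E)$.

Let $\mu_\varphi$ be the probability measure giving $u_E$ the mass $b_E(\mathcal M^n\cdot E)/(mL)^n$. Put
$$e(\varphi)=\frac{\mathcal M^{n+1}}{(n+1)\,rm\,(mL)^n},\qquad M(\varphi)=\int(A+\varphi)\,d\mu_\varphi-e(\varphi),\qquad\|\varphi\|=\sup\varphi-e(\varphi).$$

The Donaldson–Futaki invariant is at least $M(\varphi)$, with equality when $\mathcal Y_0$ is reduced. Multiplying $\chi$ by a sufficiently divisible integer makes $\mathcal Y_0$ reduced, and multiplies $M$ and $\|\cdot\|$ by that integer. Thus K-semistability means $M\ge0$. Uniform K-stability means $M\ge\varepsilon\|\cdot\|$ for some $\varepsilon>0$.

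Adding a constant, we may assume that $\varphi\ge0$. Then
$$e(\varphi)=S(\chi_\varphi),\quad\text{where }\ \chi_\varphi(s)=\min_u\big(u(s)+rl\varphi(u)\big)\ \text{ for }s\in R_l . \tag{5}$$
We will also use the standard inequalities
$$\int(\varphi'-\varphi)\,d\mu_\varphi\le(n+1)\big(e(\varphi')-e(\varphi)\big)\quad\text{if }\varphi\le\varphi', \tag{6}$$
$$e(\varphi)-\int\varphi\,d\mu_\varphi\ge\|\varphi\|/n . \tag{7}$$

We will construct test configurations from divisors by blowing up base ideals. In characteristic zero, Trusiani and Boucksom [17] bound the discrepancies of such blow-ups with multiplier ideals. The next lemma takes their place. It is close to the estimates which Mustaţă [15] obtains from test ideals on smooth varieties. Write $w(|D|)$ for the value of $w$ on the base ideal of $|D|$.

**Lemma 6.** *Let $B$ be a very ample divisor on a normal projective variety $Z$. There are an integer $j$ and an ideal $\mathfrak b$, cosupported in codimension at least two, such that*
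$$w(|D+jB|)\le\frac1q\,w(|qD|)+w(\mathfrak b)$$
*for all Cartier divisors $D$, all $q$ and all valuations $w$ of $k(Z)$.*

*Proof.* Let $Q$ be the section ring of $B$, and let $z$ be a smooth closed point of $Z$. Choose $x_0,\dots,x_{\dim Z}\in Q_1$ defining a finite map to projective space which is étale at $z$. The finite graded $Q^p$-module
$$Q\Big/\bigoplus_{\alpha_i<p}Q^px^\alpha$$
vanishes on the punctured cone over $z$. So there is a homogeneous $c$ with $c(z)\neq0$ and $cQ\subset\bigoplus_{\alpha_i<p}Q^px^\alpha$.

By induction, $c^{(q-1)/(p-1)}Q$ is contained in $\bigoplus_{\alpha_i<q}Q^qx^\alpha$. Hence so is $c^qQ$. This inclusion localizes. Trivializing $D$ locally, we obtain for each $s\in H^0(qD)$ an expansion
$$c^qs=\sum_\alpha s_\alpha^qx^\alpha,\qquad s_\alpha\in H^0(D+j_\alpha B),\quad j_\alpha\le\deg c .$$
The $s_\alpha$ are global because the expansion is unique. Some $s_\alpha$ satisfies $w(s_\alpha)\le w(s)/q+w(c)$.

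Take finitely many such $c$ with no common zero on the smooth locus. Let $\mathfrak b$ be the ideal they generate, and let $j$ be the largest of their degrees. Q.E.D.

**Lemma 7.** *Let $u_1,\dots,u_l$ be the orders of vanishing along prime divisors over $X$. Assume that they form one orbit under a group of semilinear automorphisms of $(X,\Delta)$. Let $\psi=\min u_i$, and let $\varphi_m$ be the test configuration defined by $\psi$ on $R_m$. Then*
$$e(\varphi_m)=S(\psi)+O(m^{-2}),\qquad M(\varphi_m)\le A(u_1)-S(\psi)+O(m^{-1}).$$

*Proof.* Note that $\varphi_m\ge0$ and $\varphi_m(u_i)=0$. So $\chi_{\varphi_m}\le\psi$, with equality on $R_m$. By (3) and (5), $e(\varphi_m)\le S(\psi)$ and $e(\varphi_m)\to S(\psi)$.

*A fixed model.* The Gauss extension of $u_i$ is the order along a divisor $E_i$ over $X\times\mathbb P^1$. For a suitable $N_0$, each $E_i$ appears on the normalized blow-up of the ideal $\mathfrak a_i=\{\operatorname{ord}_{E_i}\ge N_0\}$. Take the normalized blow-up of $\prod\mathfrak a_i$. Then take the normalized blow-up of the union of the other components of the fibre over $0$. Call the result $Z$. It carries an effective Cartier divisor $C$ whose support is the union of the components of $Z_0$ other than the $E_i$.

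Let $F$ be the fibre over $\infty$. By symmetry, $\prod\mathfrak a_i$ has the same order along every $E_i$. Also, each $E_i$ has multiplicity one in $Z_0$. Hence $Z$ has a very ample divisor $B\sim\alpha L+\gamma F+V$ with $V$ supported on $C$.

Put $D=L+F+NC$ with $N$ large. As $\psi$ is linearly bounded, the components of $C$ impose no further condition on sections. So, for all $N'\ge0$,
$$H^0(Z,mD+N'C)=\bigoplus_{\lambda\ge-m}t^{-\lambda}\{s\in R_m:\psi(s)\ge\lambda\}. \tag{8}$$
Let $(\mathcal Y_m,\mathcal M_m)$ correspond to $\varphi_m$. By (8), the moving part of $|mD|$ is $mP_m:=\mathcal M_m+mF$. We compare these divisors on common normal models. We have
$$P_m^{n+1}=(n+1)L^n\big(1+r\,e(\varphi_m)\big),\qquad \operatorname{vol}(D)=(n+1)L^n\big(1+rS(\psi)\big).$$

For fixed $j$ and all large $\ell$, the divisor $\ell D-jB$ is equivalent to a free divisor plus an effective divisor supported on $C$. Taking $j=1$, we see that $|mD|$ embeds the complement of $C$ for large $m$. Thus the $E_i$ are components of the central fibre of $\mathcal Y_m$ for large $m$.

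*The estimate for $e$.* Take $j$ and $\mathfrak b$ from Lemma 6, and fix $\ell$ as above. On the normalized blow-up of $\mathfrak b$, let $\Lambda$ be the divisor of $\mathfrak b$ plus a large multiple of $C$. Lemma 6 gives
$$w(|(m+\ell)D|)\le w(|qmD|)/q+w(\Lambda)$$
for every $w$. Therefore
$$(m+\ell)P_{m+\ell}\ \ge\ mP_{qm}+\ell D-\Lambda\ \ge\ (m+\ell)P_{qm}-\Lambda . \tag{9}$$

The $P_h$ are nef and bounded above by $D$. So there is a constant $c_0$ such that, for all $h$ and all $|\varepsilon|\le1$,
$$\operatorname{vol}(P_h+\varepsilon\Lambda)\ge P_h^{n+1}+(n+1)\varepsilon\,\Lambda\cdot P_h^n-c_0\varepsilon^2 . \tag{10}$$
This consequence of Siu's inequality is [4, Corollary 3.4]; see [7] for arbitrary fields.

The divisor of $\mathfrak b$ is exceptional over $Z$. So (8) shows that $\operatorname{vol}(D+\varepsilon\Lambda)=\operatorname{vol}(D)$ for $\varepsilon>0$. We know that $P_h^{n+1}\to\operatorname{vol}(D)$ and $\Lambda\cdot P_h^n\ge0$. Hence (10), with small positive $\varepsilon$, forces $\Lambda\cdot P_h^n\to0$.

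Now use (9), and then (10) with $h=qm$ and $\varepsilon=-1/(m+\ell)$. Letting $q\to\infty$ gives
$$P_{m+\ell}^{n+1}\ge\operatorname{vol}(D)-c_0(m+\ell)^{-2}.$$
This is the first assertion.

*The estimate for $M$.* Fix a large $m$, and write $\mathcal Y=\mathcal Y_m$. The bundle $\mathcal A=\mathcal M_m+F$ is ample and globally generated. Let $E$ be a component of $\mathcal Y_0$, and put $\mathcal F=\mathcal O(K_{\mathcal Y}+E)$.

We use Keeler's argument [11]. Let $\mathrm{Fr}$ be the $q$-th power Frobenius. For large $q$, Serre vanishing gives
$$H^i(\mathcal F\otimes\mathcal A^{q(n+2-i)})=0\qquad(1\le i\le n+1).$$
So $\mathrm{Fr}_*\mathcal F\otimes\mathcal A^{n+2}$ is $0$-regular, and hence globally generated. The trace map $\mathrm{Fr}_*\mathcal F\to\mathcal F$ is onto wherever $\mathcal Y$ and $E$ are smooth. Thus $\mathcal F\otimes\mathcal A^{n+2}$ has a section which generates it at the generic point of $E$. Over $\mathbb A^1$ we may take this section to be a $\mathbb G_m$-eigenvector.

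Regard its $r$-th power as a section of
$$r\big(K_{\mathcal Y}+\Delta_{\mathcal Y}+\mathcal Y_{0,\mathrm{red}}+(n+2)\mathcal M_m\big),$$
where $\Delta_{\mathcal Y}$ is the closure of $\Delta\times\mathbb G_m$. It has the form $t^{-\lambda}\sigma\,(dt/t)^r$, with $\sigma\in R_{m'}$ and $m'=r(n+2)m-1$. Regularity along a component of $\mathcal Y_0$ with valuation $u$ says that
$$u(\sigma)+rA(u)+r(m'+1)\varphi_m(u)\ge\lambda .$$
Equality holds for $u=u_E$. Taking $u=u_i$ for each $i$ gives $\psi(\sigma)\ge\lambda-rA(u_1)$. On the other hand,
$$\psi(\sigma)-u_E(\sigma)\le rm'\varphi_{m'}(u_E)\le rm'\varphi_{mm'}(u_E).$$
Combining these three relations, we find
$$A(u_E)+\varphi_m(u_E)\le A(u_1)+m'(\varphi_{mm'}-\varphi_m)(u_E).$$
Integrate against $\mu_{\varphi_m}$. As $\varphi_m\le\varphi_{mm'}$, we may apply (6), and we get
$$M(\varphi_m)\le A(u_1)-e(\varphi_m)+(n+1)m'\big(S(\psi)-e(\varphi_m)\big).$$
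Since $m'=O(m)$, the second assertion follows from the first. Q.E.D.

We can now prove the valuative criterion. Put $\delta(X,\Delta)=\inf_EA(E)/S(E)$.

**Theorem 8.** *Let $(X,\Delta)$ be a Fano pair in characteristic $p$.*

(a) *It is K-semistable if and only if $\delta(X,\Delta)\ge1$.*

(b) *It is uniformly K-stable if and only if $\delta(X,\Delta)>1$.*

*Proof.* By (5), $e(\varphi)\le S(u)+\varphi(u)$ for every $u$. Suppose that $A\ge(1+\varepsilon)S$ with $\varepsilon\ge0$. Then, using (7),
$$M(\varphi)\ge\int(A-S)\,d\mu_\varphi\ge\varepsilon\int S\,d\mu_\varphi\ge\varepsilon\Big(e(\varphi)-\int\varphi\,d\mu_\varphi\Big)\ge\frac\varepsilon n\|\varphi\| .$$

Conversely, suppose that $M\ge\varepsilon\|\cdot\|$ with $\varepsilon\ge0$. Apply Lemma 7 to the single valuation $u=\operatorname{ord}_E$. We get $A(u)-S(u)\ge\varepsilon(T-S(u))$, where $T=\lim_m(\sup\varphi_m)$.

Form the Okounkov body of $-(K_X+\Delta)$ with a flag beginning with $E$. Its first coordinate has range $[0,T]$ and mean $S(u)$. As the body is convex of dimension $n$, we have $S(u)\le nT/(n+1)$. Hence $A(u)\ge(1+\varepsilon/n)S(u)$. Q.E.D.

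In particular, a K-semistable Fano pair is klt. The Ding invariant $\inf(A+\varphi)-e(\varphi)$ lies between $\inf(A-S)$ and $M(\varphi)$. So K-semistability is also equivalent to Ding semistability.

## §4.

We come to the main result. Let $k_0$ be a perfect field with algebraic closure $k$. Assume that $(X,\Delta)$ is defined over $k_0$, and that a smooth algebraic group $G$ acts on it over $k_0$. The group need not be connected or reductive. If it is finite, its order may be divisible by $p$. Let $\Gamma$ be the group of semilinear automorphisms generated by $G(k)$ and $\operatorname{Gal}(k/k_0)$.

**Theorem 9.** *Assume that $(X,\Delta)$ is not K-semistable over $k$.*

(a) *Let $0<\theta\le1$ and $\delta(X,\Delta)<\theta$. There is a finite $\Gamma$-orbit $E_1,\dots,E_l$ of prime divisors over $X$ with $A(E_1)<\theta\,S(\min_i\operatorname{ord}_{E_i})$.*

(b) *There is a $G$-equivariant normal ample test configuration, defined over $k_0$, whose Donaldson–Futaki invariant is negative.*

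*Proof.* Choose a divisorial valuation $v$ with $A(v)<\theta S(v)$. Let $\mathcal C$ be the smallest set of filtrations of $R$ which contains the orbit $\Gamma v$ and is closed under midpoints. By Lemma 3, its members have discrepancy at most $A(v)$. They all satisfy $S_m(\chi)=S_m(v)$ for every $m$.

Fix a small $\varepsilon>0$ and then a large $m$. Measure the distance between two filtrations of $R_m$ by the Euclidean distance between their weights in a common basis. This makes the set of filtrations of $R_m$ a complete CAT(0) space, the vector building of $GL(R_m)$; see [3, II.10A]. The group $\Gamma$ acts on it by isometries fixing the trivial filtration.

The closure of the image of $\mathcal C$ is convex and $\Gamma$-stable. It has a unique point $\chi^*$ nearest to the trivial filtration [3, II.2.4]. By uniqueness, as in [12], $\chi^*$ is fixed by $\Gamma$. Furthermore, $\chi^*\ge0$ and $S_m(\chi^*)=S_m(v)$. Some $\chi\in\mathcal C$ satisfies $\chi^*\le\chi+\varepsilon$ on $R_m$.

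Apply Lemma 5 with $H=G^\circ$ to get $u$ and $c$. The valuation $u$ is fixed by $G^\circ$ and defined over a finite extension of $k_0$. So its $\Gamma$-orbit is finite. Let $\psi$ be the minimum over this orbit. As $\chi^*$ is $\Gamma$-invariant, $\psi+rmc\ge\chi^*-2\varepsilon$ on $R_m$. With (3), this gives
$$(1+\varepsilon)(S(\psi)+c)\ge S_m(v)-2\varepsilon,\qquad A(u)+c\le A(v)+3\varepsilon .$$
For small $\varepsilon$ and large $m$, it follows that $A(u)+c<\theta(S(\psi)+c)$. Since $c\ge0$ and $\theta\le1$, we get $A(u)<\theta S(\psi)$. In particular $u$ is not trivial. Rescaling $u$ proves (a).

By Theorem 8, $\delta(X,\Delta)<1$. So we may use (a) with $\theta=1$. Lemma 7 then gives $M(\varphi_m)<0$ for large $m$.

The filtration $\psi$ of $R_m$ is $\Gamma$-invariant. As $k_0$ is perfect and $G$ is smooth, its subspaces are defined over $k_0$ and stable under $G$. For the same reasons, the normalization $\mathcal Y_m$ is defined over $k_0$ and carries an action of $G$. Replace $\psi$ by a multiple to make the central fibre reduced. The Donaldson–Futaki invariant then equals $M$, which proves (b). Q.E.D.

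**Corollary 10.** *A Fano variety on which a smooth algebraic group acts transitively is K-semistable.*

*Proof.* The identity component also acts transitively. It would fix the centre of each divisor in Theorem 9(a), which is impossible. Q.E.D.

This includes the Fano varieties $G/P$ with $P$ non-reduced, for which Kodaira vanishing can fail [13].

## §5.

The last result follows Zhuang's plan [20] of comparing a divisor over a product with its restriction to one factor. Where he uses inversion of adjunction, we use an identity between determinants.

**Theorem 11.** *The product of two Fano pairs $(X,\Delta)$ and $(X',\Delta')$ in characteristic $p$ is K-semistable if and only if both pairs are K-semistable.*

*Proof.* We use Theorem 8 throughout. Pulling back a divisor from a factor does not change $A$ or $S$. This proves the "only if" part.

Now assume that both pairs are K-semistable, and use the same $r$ for both. First observe that
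$$S(\chi)\le a\quad\text{for every filtration }\chi\text{ of }R\text{ of discrepancy at most }a. \tag{11}$$
Indeed, apply Lemma 5 with $H$ trivial and $\chi^*=\chi|_{R_m}$. For large $m$, (3) gives
$$S_m(\chi)-2\varepsilon\le(1+\varepsilon)(S(u)+c)\le(1+\varepsilon)(a+3\varepsilon).$$
Let $m\to\infty$ and then $\varepsilon\to0$.

Let $v$ be a divisorial valuation on $X\times X'$, and let $w$ be its restriction to $K'=k(X')$. Put $n'=\dim X'$. Choose local coordinates $y_1,\dots,y_{n'}$ at a smooth closed point of a model of $X'$, such that $w$ is a multiple of $\operatorname{ord}_{y_1}$. The multiple may be zero. Let $\nu$ be the lexicographic valuation of rank $n'$ in these coordinates. Its ring $\mathcal O$ has residue field $k$ and is contained in the ring $\mathcal O_w$ of $w$.

For non-zero $f\in R_m$, put
$$\chi(f)=\sup\{v(\tilde f):\tilde f\in R_m\otimes\mathcal O\text{ reduces to }f\}.$$
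This is a filtration of $R$. Only the linear upper bound needs comment. The divisorial valuations $v+\deg$ and $w+\deg$ of $R\otimes\mathcal O_w$ are both centred at the ideal $(R_+,\mathfrak m_w)$. The local ring there is normal and essentially of finite type over $k$. On such a ring, any two divisorial valuations centred at the maximal ideal are bounded by constant multiples of one another, by the theorem of Izumi and Rees [10]. As $w(\tilde f)=0$, we get $v(\tilde f)\le Cm$.

I claim that $\chi$ has discrepancy at most $A(v)-A(w)$. Let $\omega'$ generate $r(K_{X'}+\Delta')$ at the centre of $w$, and let $J'$ be the corresponding function on $K'$. Give the field $KK'=\operatorname{Frac}(R\otimes K')$ the form $\Omega\cdot\omega'$. Extend $v$ to this field homogeneously, with a local generator of $L$ of value zero. As in (2), $a(v)=A(v)$.

Extend $W_q$ to $R\otimes K'$ by $K'$-multilinearity. This amounts to computing $\det_x$ over $K^qK'$. That field is purely inseparable of degree $q^{n'}$ over $(KK')^q$, with basis $(y^\beta)$. So its norm to $(KK')^q$ is the $q^{n'}$-th power. Transitivity of determinants gives
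$$W_q^{KK'}\big((\tilde f_jy^\beta)_{j,\beta}\big)=\big(W_q(\tilde f)\,J'(y)^\kappa\big)^{q^{n'}} .$$
Apply Lemma 2(b) to the left side and divide by $q^{n'}$. Since $\sum w(y_i)-w(J'(y))/r=A(w)$, we get
$$v(W_q(\tilde f))\ge\sum_jv(\tilde f_j)-r\kappa\big(A(v)-A(w)\big).$$
The map $W_q$ preserves $R\otimes\mathcal O$ and commutes with reduction to $R$. This proves the claim.

Finally, let $R'$ be the section ring of the second pair. Choose a basis $s_1,s_2,\dots$ of $R'_m$ with strictly increasing values of $\nu$. It diagonalizes $w$. Filter $R_m\otimes R'_m$ by the subspaces $R_m\otimes\langle s_j,s_{j+1},\dots\rangle$.

A section with leading term $f\otimes s_j$ becomes a lift of $f$ on division by $s_j$. So its value under $v$ is at most $\chi(f)+w(s_j)$. Summing the weights over the successive quotients gives $S_m(v)\le S_m(\chi)+S_m(w)$. By (11) and the K-semistability of the second pair,
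$$S(v)\le S(\chi)+S(w)\le\big(A(v)-A(w)\big)+A(w)=A(v).$$
Q.E.D.

## References

1. H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, *Adv. Math.* 365 (2020).
2. S. Bosch, U. Güntzer and R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
3. M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
4. S. Boucksom, C. Favre and M. Jonsson, Differentiability of volumes of divisors and a problem of Teissier, *J. Algebraic Geom.* 18 (2009).
5. S. Boucksom, T. Hisamoto and M. Jonsson, Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs, *Ann. Inst. Fourier* 67 (2017).
6. S. Boucksom and M. Jonsson, Global pluripotential theory over a trivially valued field, *Ann. Fac. Sci. Toulouse* 31 (2022).
7. S. D. Cutkosky, Teissier's problem on inequalities of nef divisors, *J. Algebra Appl.* 14 (2015).
8. K. Fujita, A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties, *J. Reine Angew. Math.* 751 (2019).
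9. M. Hattori and Y. Odaka, Minimization of Arakelov K-energy for many cases, arXiv:2211.03415.
10. D. Rees, Izumi's theorem, in *Commutative Algebra* (Berkeley, 1987), Springer, 1989.
11. D. Keeler, Fujita's conjecture and Frobenius amplitude, *Amer. J. Math.* 130 (2008).
12. G. Kempf, Instability in invariant theory, *Ann. of Math.* 108 (1978); first version, arXiv:1807.02890.
13. B. Totaro, The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay, *J. Algebraic Geom.* 28 (2019).
14. C. Li, K-semistability is equivariant volume minimization, *Duke Math. J.* 166 (2017).
15. M. Mustaţă, The non-nef locus in positive characteristic, in *A Celebration of Algebraic Geometry*, Clay Math. Proc. 18, 2013.
16. M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in *Nonarchimedean and Tropical Geometry*, Springer, 2016.
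17. A. Trusiani, A solution to the Yau–Tian–Donaldson conjecture through special Fujita approximations, with an appendix by S. Boucksom, arXiv:2605.30063.
18. C. Xu and Z. Zhuang, Uniqueness of the minimizer of the normalized volume function, *Camb. J. Math.* 9 (2021).
19. C. Xu and Z. Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.
20. Z. Zhuang, Product theorem for K-stability, *Adv. Math.* 371 (2020).
21. Z. Zhuang, Optimal destabilizing centers and equivariant K-stability, *Invent. Math.* 226 (2021).
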